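\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[top=3cm,bottom=3cm,left=3cm,right=3cm]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bb}{\mathbf b}
\newcommand{\ba}{\mathbf a}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cR}{\mathcal R}
\newcommand{\fd}{\mathfrak d}
\newcommand{\EL}{\mathrm{EL}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem*{problem*}{Open problem}
\numberwithin{equation}{section}

\begin{document}
\title[Minimality of the Abrikosov lattice]{Minimality of the Abrikosov lattice near the self-dual coupling}
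\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the triangular Abrikosov lattice minimizes the two-dimensional Ginzburg--Landau energy, and is the only periodic minimizer, when the coupling constant is slightly above the self-dual value and the flux density is small. Both thresholds are independent of the number of vortices and of the period cell. First we combine the Bogomolny discrepancy with a sharp gradient estimate for the vortex equations to remove clusters of vortices. Second we select a canonical pair for every set of separated zeros and show that its energy is smallest on the triangular lattice.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background and main results}
Let $\bv=(u,A)$ consist of a section and a unitary connection $D=\nabla-iA$ on a Hermitian line bundle over a flat torus $\T=\R^2/\Lambda$. With $B=\curl A$, the degree of the bundle is $N=\frac1{2\pi}\int_\T B$ and the \textit{Ginzburg--Landau energy} is
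\begin{equation}\label{energy}
E_\lambda(\bv)=\int_\T e_\lambda(\bv)\,,\qquad e_\lambda(\bv)=|Du|^2+B^2+\frac\lambda4(1-|u|^2)^2\,.
\end{equation}
At the self-dual coupling $\lambda=1$ the positions of the vortices do not affect the minimal energy \cite{Bog,JT}. For $\lambda>1$ Abrikosov \cite{Abr} predicted that they arrange themselves in a lattice, and Kleiner, Roth and Autler \cite{KRA} singled out the triangular one. It is a long-standing problem to prove that this lattice is the global minimizer; see \cite{SS,BL}.

The rigorous results known to us are of two kinds. Those of the first kind assume a lattice symmetry. Lattice solutions near the upper critical field were constructed by Odeh \cite{Odeh}, and Tzaneteas and Sigal \cite{TS} showed that in this regime the triangular one is optimal among lattices. Closest to our setting, Sigal and Tzaneteas \cite{ST} constructed lattice solutions at weak fields. Those of the second kind pass to a limit problem as $\lambda\to\infty$: the Coulomb energy of Sandier and Serfaty \cite{SS} (see also \cite{PS}), or the lowest Landau level energy of Aftalion and Serfaty \cite{AS}. Neither kind identifies the minimizer with arbitrarily many vortices at a fixed coupling and a fixed flux density.

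We do this in an open region of the phase diagram. Let $\Lambda_d=d(\mathbb Z+e^{i\pi/3}\mathbb Z)$, and let $a_d=\frac{\sqrt3}2d^2$ be the area of its cell.

\begin{thm}\label{main}
There exist $\lambda_0>1$ and $d_0>0$ with the following property. For $1<\lambda<\lambda_0$ and $d\ge d_0$ there is a critical point $\ba=\ba_{\lambda,d}$ of $E_\lambda$ on $\R^2/\Lambda_d$, of degree one and with a single zero, such that every $W^{1,2}$ pair $\bv$ of degree $N\ge1$ on any flat torus of area $Na_d$ satisfies
\[E_\lambda(\bv)\ge N E_\lambda(\ba)\,.\]
Equality holds if and only if the lifts of $\bv$ and $\ba$ to $\R^2$ agree up to a gauge transformation, a translation and a rotation.
\end{thm}

A related argument is Halavati's approach \cite{Hal} to the stability of the self-dual energy (see also \cite{Zhao}). There a pair with small Bogomolny discrepancy is treated as a perturbed solution of the vortex equations, with estimates that are uniform in the positions of the zeros. A general pair is first replaced by a better one, selected by penalization as in \cite{CL}. As in \cite{Hal}, we use the discrepancy, here to study $E_\lambda$, which is, up to a topological term, the discrepancy plus a potential of size $\lambda-1$. The constant in \cite{Hal} depends on $N$, so we do not invoke that theorem and prove local estimates instead. Formal expansions of this type appear in \cite{Luk}.

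Our thresholds come from compactness arguments and are not explicit. The rest of the phase diagram is not reached.

\begin{problem*}
Does Theorem \ref{main} hold for all $\lambda>1$ and all flux densities below the upper critical field $\lambda/2$?
\end{problem*}

\subsection{Results with an applied field}
In an applied field $h$ the degree is free, and one minimizes
\[\mathcal G_h(\bv)=\int|Du|^2+(B-h)^2+\frac\lambda4(1-|u|^2)^2\,.\]
Let $\cE_\lambda$ be the energy of the radial vortex of degree one on $\R^2$.

\begin{thm}\label{main-field}
For $\lambda$ and $d$ as in Theorem \ref{main} there is a field $h$, with $0<h-\frac{\cE_\lambda}{4\pi}\le C(\lambda-1)e^{-d/2}$, such that:
\begin{enumerate}[label=(\roman*)]
\item Every pair of any degree on any flat torus satisfies $\mathcal G_h(\bv)/|\T|\ge\mathcal G_h(\ba)/a_d$, with the same equality cases as in Theorem \ref{main}.
\item The infimum of $L^{-2}\mathcal G_h$ over all pairs on the square $(0,L)^2$, without boundary conditions, converges to $\mathcal G_h(\ba)/a_d$ as $L\to\infty$.
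\end{enumerate}
\end{thm}

On a torus $\mathcal G_h=E_\lambda-4\pi hN+h^2|\T|$, so Theorem \ref{main} is a special case of (i).

\subsection{Outline of the proof}
The argument has four parts.

\fbox{\textbf{Step 1.}} In Section \ref{sec-vortex} we show that the single vortex has the largest gradient among all entire solutions of the vortex equations, in the spirit of Modica's estimate \cite{Mod}. As a result the first order term in $\lambda-1$ is a divergence plus a nonnegative density, which vanishes only for the vacuum and the single vortex.

\fbox{\textbf{Step 2.}} In Section \ref{sec-selection} a penalized equation selects a pair $\Phi_\lambda(Z)$ for every separated set $Z$. This is a Lyapunov--Schmidt reduction, like those in \cite{Stu,GS2,ST}. In Section \ref{sec-interaction} we expand its energy. The leading term is the classical pair interaction \cite{Spe}, and the remainder carries a factor $\lambda-1$.

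\fbox{\textbf{Step 3.}} In Section \ref{sec-clusters} we show that a solution which is not of the form $\Phi_\lambda(Z)$ can be improved by deleting its clusters.

\fbox{\textbf{Step 4.}} In Section \ref{sec-crystal} we minimize over $Z$, following the general plan of Theil's crystallization theorem \cite{The}. Defects are controlled by the areas of Voronoi cells, and the many-body terms act as a small change of pressure.

\section{The vortex equations}\label{sec-vortex}
Pairs on a torus are identified with their lifts to $\R^2$. The constants $C,c>0$ never depend on $\lambda$, $d$, the torus or the vortex set. We write $\langle a,b\rangle=\operatorname{Re}(\bar ab)$, $\nabla^\perp=(-\partial_2,\partial_1)$ and
\[\eta=\lambda-1\,,\quad m=1-|u|^2\,,\quad J=\langle iu,Du\rangle\,,\quad\psi=D_1u+iD_2u\,,\quad\beta=B-\tfrac m2\,.\]

\subsection{The discrepancy and a priori bounds}
Bogomolny's identity reads
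\begin{equation}\label{bog}
e_\lambda=|\psi|^2+\beta^2+\frac\eta4m^2+B+\curl J\,.
\end{equation}
We call $|\psi|^2+\beta^2$ the \textit{discrepancy}. A \textit{solution} is a smooth pair with
\[\EL_\lambda(\bv):=\Big(-D^2u-\frac\lambda2mu\,,\ -\nabla^\perp B-J\Big)=0\,.\]
Solutions satisfy
\begin{equation}\label{scalar}
(-\Delta+\lambda)\frac m2=|Du|^2+\frac\lambda2m^2\,,\qquad(-\Delta+1)B=2\langle iD_1u,D_2u\rangle+mB\,.
\end{equation}
Let $1\le\lambda\le2$. On a torus the maximum principle gives $|u|\le1$. By \eqref{scalar} we have $(-\Delta+|u|^2)(\pm B-\frac m2-\frac\eta2)\le0$, so also $|B|\le1$ unless $u\equiv0$. Solutions are real analytic in local Coulomb gauges \cite{JT}. By elliptic regularity, entire solutions with $|u|,|B|\le1$ form a compact family in $C^\infty_{loc}$ modulo gauge.

A pair is \textit{self-dual} if $\psi=\beta=0$; it is then a solution for $\lambda=1$. If $u\not\equiv0$, its zeros are isolated and $w=-\log|u|^2$ satisfies
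\[-\Delta w+1-e^{-w}=4\pi\sum_{u(z)=0}\delta_z\,,\qquad 2|Du|^2=|u|^2|\nabla w|^2\,,\]
with zeros counted with multiplicity. Let $\bv_*=(u_*,A_*)$ be the radial self-dual pair with one simple zero at the origin \cite{JT}. Its profiles $w_*(r)$ and $m_*(r)$ decay exponentially. The function $g=-w_*'$ satisfies $rg(r)=\int_r^\infty m_*(t)\,t\,dt>0$. We set $s=m_*/g$.

\subsection{A gradient estimate and a calibration}
Let $\mathcal S$ be the set of entire self-dual pairs with $|u|\le1$. By the strong maximum principle, a pair in $\mathcal S$ either has $m\equiv0$ (the vacuum) or has $m>0$. In the second case define $\varrho\ge0$ and $Q\ge0$ by
\[m=m_*(\varrho)\,,\qquad|Du|=Q\,|Du_*|(\varrho)\,.\]
Both $|u_*|^2$ and $|Du_*|^2$ are smooth functions of $r^2$. The first has positive derivative and the second is positive, so $\varrho^2$ and $Q^2$ are smooth. Where $u\ne0$ we have $Q=|\nabla\varrho|$.

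\begin{lemma}\label{gradient}
Every pair in $\mathcal S$ other than the vacuum satisfies $Q\le1$.
\end{lemma}
\begin{proof}
\fbox{\textit{Step 1}.} From $m_*'=-(1-m_*)g$ and $g'=-m_*-g/r$ we get
\[s'=s^2+\frac sr-1+m_*\,.\]
Hence $s<1$, since otherwise $s$ would blow up at a finite radius. We claim that
\[k:=s'+\frac{2s}r=s^2+\frac{3s}r-1+m_*>0\,.\]
Indeed $k(0^+)=\frac32$. At a zero of $k$ we have $s'<0$, and so $k'=(2s+\frac3r)s'-\frac{3s}{r^2}+m_*'<0$. Thus $k$ would stay negative after its first zero. Then $r^2s$ would decrease, giving $s\to0$ and $s'\to-1$, which contradicts $s>0$.

\fbox{\textit{Step 2}.} Where $u\ne0$, the equation $\Delta w=m$ becomes
\begin{equation}\label{rho-eq}
\Delta\varrho=s(\varrho)(Q^2-1)+Q^2/\varrho\,.
\end{equation}
In the plane, $\Delta\log|\nabla\varrho|=\dv(|\nabla\varrho|^{-2}\Delta\varrho\,\nabla\varrho)$ away from critical points. Inserting \eqref{rho-eq} gives
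\begin{equation}\label{Q-eq}
\Delta\log Q-2sQ^{-2}\nabla\varrho\cdot\nabla\log Q=(Q^2-1)\big[k+s^2(1-Q^{-2})\big]\,.
\end{equation}
This extends by continuity to zeros of $u$ at which $Q>0$. Therefore $Q$ has no local maximum larger than $1$.

\fbox{\textit{Step 3}.} Suppose that the supremum of $Q$ over all points and all pairs exceeds $1$. Take a maximizing sequence, translated to the origin. If $m_n(0)\not\to0$, the supremum is attained by compactness, contradicting Step 2. Otherwise the limit pair is the vacuum, so $w_n\to0$ locally uniformly. By Harnack's inequality a subsequence of $w_n/w_n(0)$ converges in $C^1_{loc}$ to a positive entire solution $W$ of $\Delta W=W$. Such a function is a positive superposition of the exponentials $e^{\theta\cdot x}$ with $|\theta|=1$ \cite{CaL}, so $|\nabla W|\le W$. Since $Q=s|\nabla w|/m$ and $s<1$, we get $\limsup Q_n(0)\le1$, again a contradiction.
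\end{proof}

Define
\[\bar m(r)=\frac{\int_r^\infty m_*^2\,t\,dt}{\int_r^\infty m_*\,t\,dt}<m_*(r)\,,\qquad\omega=\bar m(0)\in(0,1)\,,\]
so that $\bar m'=-s(m_*-\bar m)$. Define $\Theta$ on $[0,1)$ by $\Theta(|u_*|^2)=(\omega-\bar m)/(4|u_*|^2)$, and set $\Theta=\omega/4$ on $[1,\infty)$. It is smooth on $[0,1)$. It is also Lipschitz, because $0\le d\bar m/dm_*\le s^2/(1-m_*)$. For any pair put $\cJ=\Theta(|u|^2)\nabla|u|^2$.

\begin{proposition}\label{calibration}
For every pair in $\mathcal S$ we have
\begin{equation}\label{cal}
\frac14m^2-\frac\omega2B=\dv\cJ+\cD\,,
\end{equation}
where $\cD\ge0$ is continuous. If $\cD$ vanishes on an open set, the pair is gauge equivalent to the vacuum or to a translate of $\bv_*$.
\end{proposition}
\begin{proof}
The vacuum has $\cD=0$, and $u\equiv0$ has $\cD=\frac14(1-\omega)>0$. In the other cases $\cJ=\frac14(\bar m(\varrho)-\omega)\nabla w$ away from the zeros. Hence $\dv\cJ=\frac14m[\bar m-\omega+(m-\bar m)Q^2]$, and
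\[\cD=\tfrac14m\,(m-\bar m(\varrho))(1-Q^2)\ge0\,.\]
If $\cD=0$ on an open set, then on a smaller disc $|\nabla\varrho|=1$ and, by \eqref{rho-eq}, $\Delta\varrho=1/\varrho$. The Hessian of $\varrho^2/2$ is then the identity, so $\varrho=|x-x_0|$ there. By analyticity $|u|=|u_*(\cdot-x_0)|$ everywhere, and a self-dual pair is determined by $|u|$ up to gauge.
\end{proof}

\section{A selection principle for separated vortices}\label{sec-selection}
\subsection{The selected pair}
Let $R_0$ be large, and let $\chi$ be a cut-off equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Let $\bb$ be the pair with section $|u_*|^{\chi(|x|/R_0)}u_*/|u_*|$ and with connection determined by $\psi=0$. It differs from $\bv_*$ by $O(e^{-cR_0})$, and it is a vacuum outside $B_{R_0}$.

A set $Z\subset\R^2$ is \textit{$r$-separated} if its points have mutual distances at least $r$, and \textit{admissible} if it is $10R_0$-separated. It may be empty or infinite. For admissible $Z$ let $\bb_Z=(u_\bb,A_\bb)$ be the tensor product of the translates of $\bb$ to the points of $Z$. For a perturbation $\bw=(\xi,a)$ let $|\bw|_{k,x}$ be its $C^{k,1/2}$ norm on $B_1(x)$, computed with the connection $A_\bb$, and let $\|\bw\|_k=\sup_x|\bw|_{k,x}$. We also fix smooth functions with $\phi_\infty^2+\sum_{z\in Z}\phi_z^2=1$, where $\phi_z=1$ on $B_{2R_0}(z)$, $\supp\phi_z\subset B_{4R_0}(z)$, and the derivatives are $O(1/R_0)$.

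\begin{proposition}\label{selection}
There are $\delta_0,\kappa\in(0,1)$ such that the following holds if $R_0^{-1}$ and $\lambda_1-1>0$ are small enough. For every admissible $Z$ and $\lambda\in[1,\lambda_1]$ there is a pair $\Phi_\lambda(Z)$ with these properties.
\begin{enumerate}[label=(\roman*)]
\item $\Phi_\lambda$ commutes with translations and rotations, and $\Phi_\lambda(\emptyset)$ is the vacuum. If $Z$ is $\Lambda$-periodic, then $\Phi_\lambda(Z)$ is a pair of degree $\#(Z/\Lambda)$ on $\T$.
\item If $\|\bv-\bb_Z\|_2\le\delta_0$ and $u=0$ on $Z$, then after a gauge transformation of $\bv$
\[|\bv-\Phi_\lambda(Z)|_{2,x}\le C\sup_ye^{-\kappa|x-y|}|\EL_\lambda(\bv)|_{0,y}\,.\]
\item If $Z$ and $Z'$ agree in $B_L(x)$, then $|\Phi_\lambda(Z)-\Phi_\lambda(Z')|_{2,x}\le Ce^{-\kappa L}$.
\item Let $Z$ be $(10R_0+2)$-separated. For a displacement $\zeta=(\zeta_z)$ with $\|\zeta\|_\infty\le1$ put $T_\zeta=\mathrm{id}+\sum_z\phi_z\zeta_z$. For every $Y\subset Z$, the map $(\lambda,\zeta)\mapsto T_\zeta^*\Phi_\lambda(Y+\zeta)$ has uniformly bounded derivatives of every order in the norm $\|\cdot\|_2$. Also $\|\Phi_\lambda(Z)-\Phi_1(Z)\|_2\le C\eta$.
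\item $\Phi_1(Z)$ is self-dual, with simple zeros exactly on $Z$. The pairs $\Phi_\lambda(\{0\})$ and $\Phi_\lambda(\Lambda_d)$ are solutions, with simple zeros exactly on $\{0\}$ and on $\Lambda_d$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Gamma\gamma=(i\gamma u_\bb,\nabla\gamma)$ be the infinitesimal gauge action, with adjoint $\Gamma^*\bw=\langle iu_\bb,\xi\rangle-\dv a$. Let $\mathcal L_*$ be the linearization of $\EL_1$ at $\bv_*$ plus the corresponding term $\Gamma\Gamma^*$. We use the nondegeneracy of the vortex \cite{Stu,GS1}: the $L^2$ kernel of the self-adjoint operator $\mathcal L_*$ is the real span of the translation modes
\[(D_1u_*,(0,B_*))\,,\qquad(D_2u_*,(-B_*,0))\,.\]
Since the zero of $u_*$ is simple, for each $\bw$ there is a unique kernel element $\mathbf t$ whose first component equals $\xi(0)$ at the origin. Put $\mathcal K\bw=\chi(|x|)\mathbf t$, and let $\mathcal K_z$ be the translate of $\mathcal K$ to $z$. Consider the penalized equation
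\begin{equation}\label{penalized}
\mathcal F(\bw):=\EL_\lambda(\bb_Z+\bw)+\Gamma\Gamma^*\bw+\sum_{z\in Z}\mathcal K_z\bw=0\,.
\end{equation}
Let $\mathcal M_Z$ be its linearization at $\bw=0$, $\lambda=1$. It is uniformly invertible by Lemma \ref{linear}. On the ball $\|\bw\|_2\le\delta_1$, the map $\mathcal F-\mathcal M_Z$ is local and has Lipschitz constant $O(\delta_1+\eta)$. Moreover $\|\mathcal F(0)\|_0\le C(\eta+e^{-cR_0})$. Hence, for a small fixed $\delta_1$, equation \eqref{penalized} has a unique solution $\bw_Z$ in this ball. We set $\Phi_\lambda(Z)=\bb_Z+\bw_Z$. By Lemma \ref{linear}, every $\bw$ in the ball satisfies
\begin{equation}\label{weighted}
|\bw-\bw_Z|_{2,x}\le C\sup_ye^{-\kappa|x-y|}|\mathcal F(\bw)|_{0,y}\,.
\end{equation}
Here $\delta_1$ and $C$ do not depend on $R_0$.

Part (i) follows from uniqueness. For (ii), write $\bv=\bb_Z+(\xi,a)$. The transformed pair $\bv^\gamma=(e^{i\gamma}u,A+\nabla\gamma)$ satisfies $\Gamma^*(\bv^\gamma-\bb_Z)=0$ if
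\[-\Delta\gamma+\langle iu_\bb,e^{i\gamma}u\rangle=\dv a\,.\]
By Lemma \ref{linear} and the contraction principle, this equation has a solution with $\|\gamma\|_3\le C\delta_0$. Since $u$ vanishes on $Z$, we get $\mathcal F(\bv^\gamma-\bb_Z)=\EL_\lambda(\bv^\gamma)$, and \eqref{weighted} applies. For (iii), apply \eqref{weighted} to the perturbation obtained by joining $\bw_{Z'}$ to $\bw_Z$ with a cut-off just inside $\partial B_{L-R_0}(x)$.

For (iv), the diffeomorphism $T_\zeta$ translates each core rigidly, so $T_\zeta^*\bb_{Y+\zeta}=\bb_Y$. The pull-back of \eqref{penalized} is polynomial in $\bw$, and its coefficients depend smoothly and uniformly on $(\lambda,\zeta)$. The claim follows from the implicit function theorem. The last estimate follows from \eqref{weighted}.

For (v), the pair $(e^\phi u_\bb,A_\bb-\nabla^\perp\phi)$ has $\psi=0$. It is self-dual if
\[-\Delta\phi+\tfrac12|u_\bb|^2(e^{2\phi}-1)=-\beta(\bb_Z)\,.\]
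The right hand side is $O(e^{-cR_0})$, so there is a small solution. By (ii) the resulting pair is $\Phi_1(Z)$ up to gauge. Finally let $Z=\{0\}$ or $Z=\Lambda_d$. The rotation by $\pi$ around $z\in Z$ preserves $Z$ and acts as $-1$ on the fibre over $z$, so $\xi(z)=0$. Thus $\EL_\lambda(\Phi_\lambda(Z))=-\Gamma\sigma$, where $\sigma=\Gamma^*\bw_Z$. Gauge invariance of the energy gives $(-\Delta+\langle u,u_\bb\rangle)\sigma=0$, so $\sigma=0$ by Lemma \ref{linear}. The claims about the zeros follow from the $C^1$ closeness to $\bb_Z$.
\end{proof}

We fix $R_0$ and $\lambda_1<1.1$ so that the errors $O(\eta+e^{-cR_0})$ below are much smaller than $\delta_0$. The pair $\Phi_\lambda(\{0\})$ is the radial vortex, and $\cE_\lambda$ denotes its energy. By (iii), (iv) and (v) its discrepancy is at most $C\min(\eta,e^{-\kappa|x|})^2$. Since $\int m_*=4\pi$, identity \eqref{bog} gives
\begin{equation}\label{unit}
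\cE_\lambda=2\pi+\pi\omega\eta+o(\eta)\,.
\end{equation}

\subsection{Superadditivity at first order}
For periodic $Y$ let $\cD_Y$ be the density in \eqref{cal} for the pair $\Phi_1(Y)\in\mathcal S$.

\begin{lemma}\label{super}
If $R$ is large enough and $Y=Y_1\sqcup Y_2$ is $R$-separated, with $Y_1,Y_2$ periodic, then $\int_\T\cD_Y\ge\int_\T\cD_{Y_1}+\int_\T\cD_{Y_2}$.
\end{lemma}
\begin{proof}
Let $w,m$ and $w_i,m_i$ belong to $\Phi_1(Y)$ and $\Phi_1(Y_i)$. By \eqref{cal} it suffices to show that $\int m^2\ge\int m_1^2+m_2^2$. Put $m_0=m_1+m_2-m_1m_2$. The smooth function $v=w-w_1-w_2$ satisfies
\[-\Delta v+f=m_1m_2\,,\qquad f:=m-m_0=(1-m_0)(1-e^{-v})\,.\]
Testing with its negative part gives $v\ge0$, so $f\le v$. Hence $v\ge v_0:=K*(m_1m_2)$, where $K>0$ is the Green function of $1-\Delta$ on $\R^2$. As $v_0\le1$, we get $f\ge\frac12(1-m_0)v_0$. Therefore
\[\int m^2-m_1^2-m_2^2\ge\int m_0^2-m_1^2-m_2^2+2m_0f\ge\int m_1m_2\Big[2(1-m_0)+K*\big(m_0(1-m_0)\big)-m_1m_2\Big].\]
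By Proposition \ref{selection}(iii), $m_i\le Ce^{-\kappa\dist(\cdot,Y_i)}$, so $m_1m_2\le Ce^{-\kappa R}$. If $m_0(x)>\frac34$, then $x$ is within a bounded distance of a point where $m_0=\frac12$. Since $m_0$ is uniformly Lipschitz, the convolution is at least $c$ at such a point $x$. Thus the bracket is everywhere positive for large $R$.
\end{proof}

\section{The interaction energy}\label{sec-interaction}
We use the Landau--Kolmogorov interpolation inequalities in the following form. Suppose that a function of $\lambda\in[1,\lambda_1]$ and $\|\zeta\|_\infty\le1$ has derivatives of every order bounded by fixed constants, and is $O(\tau)$ with $\tau\le1$. Then its derivatives of any fixed order are $O(\tau^{0.99})$ for $\|\zeta\|_\infty\le\frac12$.

\subsection{Tails of the vortex}
Let $K_0$ and $I_0$ be the modified Bessel functions.

\begin{lemma}\label{tails}
For the pair $\Phi_\lambda(\{0\})$, the quantities $m$, $B$, $Du$ and their derivatives are $O(e^{-0.99|x|})$. For $|x|\ge1$ we have, together with first derivatives,
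\[B=pK_0(|x|)+O(e^{-1.9|x|})\,,\qquad\frac m2=qK_0(\sqrt\lambda|x|)+O(e^{-1.9|x|})\,,\]
where $c\le q\le C$ and $|p-q|\le C\eta$.
\end{lemma}
\begin{proof}
By Proposition \ref{selection}(iii) these quantities decay at some rate $a>0$. The right hand sides of \eqref{scalar} are quadratic, and $\bar uDu=-\frac12\nabla m-i\nabla^\perp B$. So the rate improves to $\min(2a,0.99)$, and we iterate. The right hand sides $S_m,S_B$ of \eqref{scalar} are then radial and $O(e^{-1.98|x|})$. Variation of constants gives the expansions, with
\[p=\frac1{2\pi}\int I_0(|x|)S_B\,,\qquad q=\frac1{2\pi}\int I_0(\sqrt\lambda|x|)S_m>0\,.\]
By Proposition \ref{selection}(iv) and interpolation, $\partial_\lambda S_m$ and $\partial_\lambda S_B$ are $O(e^{-1.9|x|})$. Hence $p$ and $q$ are Lipschitz in $\lambda$. They agree at $\lambda=1$, where $B=m/2$.
\end{proof}

Define the pair potential
\[U(r)=4\pi\big(p^2K_0(r)-q^2K_0(\sqrt\lambda r)\big)\,,\]
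which vanishes for $\lambda=1$. Since $K_0^{(k+1)}/K_0^{(k)}=-1+O(1/r)$, we have
\[\frac{q^2\lambda^{k/2}K_0^{(k)}(\sqrt\lambda r)}{p^2K_0^{(k)}(r)}=e^{-(\sqrt\lambda-1)r}(1+O(\eta))\,.\]
For $k=0,1,2$, small $\eta>0$ and large $r$, it follows that
\[(-1)^kU^{(k)}(r)=4\pi p^2K_0(r)\big(1-e^{-(\sqrt\lambda-1)r}\big)(1+O(1/r))\,.\]
In particular
\begin{equation}\label{U}
c\eta\,r^{-1/2}e^{-r}\le U(r)\le C\eta\,r^{1/2}e^{-r}\,,\qquad-\frac{U'}U=1+O(1/r)\,,\qquad\frac{U''}U=1+O(1/r)\,.
\end{equation}

\subsection{The cost of adding a vortex}
For admissible $Z=Y\sqcup\{z\}$ define
\[H(z|Y)=\int_{\R^2}\big[e_\lambda(\Phi_\lambda(Z))-e_\lambda(\Phi_\lambda(Y))\big]-\cE_\lambda\,,\qquad\cR(z|Y)=H(z|Y)-\sum_{y\in Y}U(|z-y|)\,.\]
The integral converges by Proposition \ref{selection}(iii). We denote by $\|\cdot\|_*$ the $C^2$ norm with respect to displacements of $Z$ with $\|\zeta\|_\infty\le\frac12$.

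\begin{proposition}\label{marginal}
If $Z$ is $r$-separated with $r\ge10R_0+2$, then
\[\|\cR(z|Y)\|_*\le C\eta e^{-1.15r}\,,\qquad\|\cR(z|Y)-\cR(z|Y\cap B_L(z))\|_*\le C\eta e^{-\kappa L/4}\,.\]
\end{proposition}
\begin{proof}
\fbox{\textit{Step 1}.} We first reduce to a pointwise bound. Pull back the integrand of $H$ by $T_\zeta$. It is $O(e^{-\kappa|x-z|})$, and its derivatives in $(\lambda,\zeta)$ are bounded by Proposition \ref{selection}(iv). By interpolation these derivatives decay exponentially as well. So all derivatives of $\cR$ are uniformly bounded.

Replacing $Y$ by $Y\cap B_L(z)$ changes the integrand by at most $C\min(e^{-\kappa|x-z|},e^{-\kappa(L-|x-z|)})$, and so changes $\cR$ by $O(e^{-\kappa L/3})$. At $\lambda=1$ we have $\cR=0$, because a self-dual pair with $n<\infty$ zeros has energy $2\pi n$. Interpolating with one additional derivative in $\lambda$ therefore yields the factor $\eta$. This proves the second estimate. It also reduces the first one to
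\begin{equation}\label{C0}
|\cR(z|Y)|\le Ce^{-1.2r}\quad\text{for finite }Y\,.
\end{equation}

\fbox{\textit{Step 2}.} Let $(u_y,A_y)$ be the translate of $\Phi_\lambda(\{0\})$ to $y$, and put $\epsilon_y(x)=e^{-0.99|x-y|}$. Let $\Pi_Z=(\prod_{y\in Z}u_y,\sum_{y\in Z}A_y)$. The sum of the distances from any point to two points of $Z$ is at least $r$, and to three points at least $\frac32r$. Reserving $0.05$ of the exponent for summation, we get
\begin{equation}\label{sums}
\sum_{y\ne y'\in Z}\epsilon_y\epsilon_{y'}\le Ce^{-0.94r}\,,\qquad\int\epsilon_z\sum_{y\ne y'\in Y}\epsilon_y\epsilon_{y'}\le Ce^{-1.4r}\,.
\end{equation}
Each factor of $\Pi_Z$ is a solution, so every term of $\EL_\lambda(\Pi_Z)$ contains two different tails. Thus $\|\EL_\lambda(\Pi_Z)\|_0\le Ce^{-0.94r}$. By \eqref{weighted}, $\Pi_Z$ is $\delta_0$-close to $\bb_Z$. Proposition \ref{selection}(ii) now gives $\Phi_\lambda(Z)=\Pi_Z+\bw'$ modulo gauge, with $\|\bw'\|_2\le Ce^{-0.94r}$.

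Choose a cut-off $\varphi$ with bounded gradient which equals $1$ on $B_{2r/\kappa}(z)$, is supported in $B_{Cr}(z)$, and is constant on each disc $B_{r/3}(y)$, $y\in Z$. On $\supp\nabla\varphi$ the pair $\Pi_Z$ has $|Du|+|B|\le Ce^{-0.94r/3}$. We expand the energy and integrate the linear term by parts:
\[\Big|\int\varphi\big[e_\lambda(\Phi_\lambda(Z))-e_\lambda(\Pi_Z)\big]\Big|\le Cr^2\big(e^{-1.88r}+e^{-0.94(1+\frac13)r}\big)\le Ce^{-1.2r}\,.\]
The same holds for $Y$. The integrand of $H$ and its analogue for $\Pi$ both contribute $O(re^{-2r})$ outside $B_{2r/\kappa}(z)$. So in \eqref{C0} we may replace $\Phi_\lambda$ by $\Pi$.

\fbox{\textit{Step 3}.} Expanding the products $\prod(1-m_y)$, we can write $e_\lambda(\Pi_Z)=\sum_{\emptyset\ne X\subset Z}e_X$. Here $e_X$ depends only on $X$, and $|e_X|\le\prod_{y\in X}C\epsilon_y$. By \eqref{sums}, the sets $X\ni z$ with at least three points contribute $O(e^{-1.4r})$. For two points,
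\begin{align*}
e_{\{z,y\}}&=-|Du_z|^2m_y+\tfrac12\nabla m_z\cdot\nabla m_y+\tfrac\lambda2m_z(1-m_z)m_y+2J_z\cdot J_y+2B_zB_y+O(\epsilon_z\epsilon_y^2)\\
&=\dv\big(\tfrac12m_y\nabla m_z+2B_z\nabla B_y\big)+O(\epsilon_z\epsilon_y^2)\,,
\end{align*}
where we used \eqref{scalar} and $J=-\nabla^\perp B$. We integrate this over the half plane closer to $z$, and the symmetric formula over the other half. Let $\ell$ be the bisector, $n$ its normal pointing towards $y$, and $t=|z-y|$. Then
\[\int e_{\{z,y\}}=\int_\ell2(B_z\partial_nB_y-B_y\partial_nB_z)-\tfrac12(m_z\partial_nm_y-m_y\partial_nm_z)+O(e^{-1.4t})\,.\]
For $k_z=K_0(a|x-z|)$, Green's formula gives $\int_\ell(k_z\partial_nk_y-k_y\partial_nk_z)=2\pi K_0(at)$. By Lemma \ref{tails} we conclude that $\int e_{\{z,y\}}=U(t)+O(e^{-1.4t})$. Summing over $y$ proves \eqref{C0}.
\end{proof}

To distribute the energy among the vortices we insert them in random order, as in Shapley's formula \cite{Sha}. Attach independent uniform labels $\theta_y\in[0,1]$ to the points. If $Z'\subset Z$ are periodic, then
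\begin{equation}\label{insertion}
E_\lambda(\Phi_\lambda(Z))-E_\lambda(\Phi_\lambda(Z'))=\sum_{z\in(Z\setminus Z')/\Lambda}\Big[\cE_\lambda+\mathbb E\,H\big(z\,\big|\,Z'\cup\{y\in Z:\theta_y<\theta_z\}\big)\Big].
\end{equation}
For finite sets in the plane the analogous identity is a telescoping sum. The periodic case follows by intersecting with large discs, dividing by the area and using locality.

We now fix $R\ge10R_0+2$ so large that Lemma \ref{super} holds and that, for all $r\ge R$,
\begin{equation}\label{R}
-U'(r)\ge\tfrac12U(r)>0\,,\qquad U''(r)\ge\tfrac12U(r)\,,\qquad|\cR(z|Y)|\le\tfrac14U(r)\,.
\end{equation}
The last bound is for $r$-separated sets. This choice is independent of the small $\eta>0$, by \eqref{U} and Proposition \ref{marginal}.

\section{Removing the clusters}\label{sec-clusters}
For a chemical potential $\mu$ we set $G=E_\lambda-\mu N$. By \eqref{bog},
\[G(\bv)=\int_\T\mathsf g(\bv)\,,\qquad\mathsf g=|\psi|^2+\beta^2+\frac\eta4m^2-\frac{\mu-2\pi}{2\pi}B\,.\]

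\begin{proposition}\label{clusters}
There is $\theta>0$ with the following property. Let $0<\eta<\theta$ and $|\mu-\cE_\lambda|\le\theta\eta$, and let $\bv$ be a solution on $\T$ with $u\not\equiv0$. Then there is an $R$-separated periodic set $Y$ such that either $\bv$ is gauge equivalent to $\Phi_\lambda(Y)$, or $G(\bv)>G(\Phi_\lambda(Y))$.
\end{proposition}

In this section $o(1)$ denotes a quantity that tends to zero with $\theta$. By \eqref{unit} we have $\frac{\mu-2\pi}{2\pi}=\eta(\frac\omega2+o(1))$. For a test function $\varphi\ge0$ define
\[I(\bv,\varphi)=\int\eta^{-1}\varphi\,\mathsf g(\bv)+\nabla\varphi\cdot\cJ(\bv)\,.\]
Let $\delta>0$ be a small constant depending on $R$, to be fixed below. A point $x$ is \textit{regular} for $\bv$ if, in some gauge, $\bv$ is $\delta$-close in $C^5(B_{3R}(x))$ to the vacuum or to a translate of $\bv_*$. Fix $0\le\varphi_0\in C_c^\infty(B_1)$ with integral $1$.

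\subsection{The local gain}
\begin{lemma}\label{gain}
Let $\bv$ be an entire solution with $|u|,|B|\le1$.
\begin{enumerate}[label=(\roman*)]
\item $I(\bv,\varphi)\ge-o(1)$, uniformly for $\varphi\ge0$ in a bounded subset of $C^2_c(B_1)$.
\item There is $c_0>0$ such that, for small $\theta$, $I(\bv,\varphi_0)\ge c_0$ whenever $B_1$ contains a point that is not regular.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider sequences with $\theta_n\to0$ and $I(\bv_n,\varphi_n)$ bounded above. We may assume that $\varphi_n\to\varphi$ in $C^1$, and that $\bv_n$ converges in $C^\infty_{loc}$ to a solution $\bv_\infty$ for $\lambda=1$. If $\varphi=0$, then $\liminf I(\bv_n,\varphi_n)\ge0$.

Suppose that $\varphi\ne0$. Since $\int\varphi_n(|\psi_n|^2+\beta_n^2)\le C\eta_n$, the discrepancy of $\bv_\infty$ vanishes on an open set. By analyticity $\bv_\infty\in\mathcal S$. Proposition \ref{calibration} gives
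\[\liminf I(\bv_n,\varphi_n)\ge\int\varphi\,\cD\ge0\,,\]
which proves (i). If (ii) failed, we would obtain a limit with $\int\varphi_0\cD=0$. This limit is the vacuum or a translate of $\bv_*$. But then all points of $B_1$ are regular for large $n$, a contradiction.
\end{proof}

\subsection{Combining near and far estimates}
\begin{proof}[Proof of Proposition \ref{clusters}]
Let $S$ be the set of points that are not regular, and $S_t=\{\dist(\cdot,S)<t\}$. Let $X$ be the set of regular zeros of $u$.

\fbox{\textit{Step 1}.} We compare $\bv$ with $\Phi_\lambda(X)$ away from $S$. For small $\delta$, the pair $\bv$ is $C\delta$-close to $\bv_*(\cdot-y)$ on $B_R(y)$ for each $y\in X$, and $y$ is the only zero in this disc. So $X$ is $R$-separated. If $x\notin S_{4R}$, all zeros in $B_{4R}(x)$ belong to $X$. If moreover $\dist(x,X)\ge R_0$, then $\bv$ is $C(\delta+e^{-cR_0})$-close to the vacuum near $x$.

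Outside the discs $B_2(y)$, $y\in X$, we use the gauge in which $u$ has the phase of $u_\bb$. On the annuli $B_3(y)\setminus B_2(y)$ it differs by a phase $O(\delta)$ from the gauge given near $y$, and we interpolate between the two. In this way $\bv=\bb_X+\bw$ outside $S_{4R}$, with $|\bw|_{2,x}\le C(\delta+e^{-cR_0})$.

Multiply $\bw$ by a cut-off that vanishes on $S_{4R}$ and equals $1$ outside $S_{5R}$. The resulting pair vanishes on $X$ and is a solution outside $S_{5R}$. It is $\delta_0$-close to $\bb_X$ once $\delta$ is fixed small enough. Proposition \ref{selection}(ii) gives, modulo gauge,
\begin{equation}\label{far}
|\bv-\Phi_\lambda(X)|_{2,x}\le Ce^{-\kappa\dist(x,S)}\qquad\text{for }x\notin S_{6R}\,.
\end{equation}
If $S=\emptyset$, this is the first alternative with $Y=X$. So assume $S\ne\emptyset$.

\fbox{\textit{Step 2}.} Let $\sigma>0$ be the area of $S_1$ in $\T$. For $x\in S_t$ the disc $B_{t+1}(x)$ contains a unit disc lying in $S_1$. Integrating in $x$ gives $|S_t|\le(t+1)^2\sigma$.

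For $L\ge6R$ take a periodic partition of unity $\varphi_1+\varphi_2+\varphi_3=1$, bounded in $C^2$ independently of $L$. We require that $\varphi_1$ equal $1$ on $S_L$ and vanish outside $S_{L+1}$, and that $\varphi_1+\varphi_2$ equal $1$ on $S_{3L}$ and vanish outside $S_{3L+1}$. Put
\[Y=X\setminus S_{2L}\,,\qquad Y'=X\cap S_{2L}\,.\]
From now on integrals are over $\T$. We write $\mathrm{err}$ for any quantity bounded by $(CL^2e^{-\kappa L}+o(1))\sigma$, where $o(1)$ is for fixed $L$.

The function $\varphi_1$ is the superposition of the functions $\varphi_1\varphi_0(\cdot-x)$. Applying Lemma \ref{gain}(ii) for $x\in S_1$, and Lemma \ref{gain}(i) for the other $x\in S_{L+2}$, we get
\begin{equation}\label{near}
I(\bv,\varphi_1)\ge c_0\sigma-\mathrm{err}\,.
\end{equation}

\fbox{\textit{Step 3}.} A selected pair $\Phi=\Phi_\lambda(Z)$ has $|\psi|+|\beta|\le C\eta$, by Proposition \ref{selection}(iv) and (v). By convexity, $|\psi(\bv)|^2\ge|\psi(\Phi)|^2-C\eta|\psi(\bv)-\psi(\Phi)|$, and likewise for $\beta$. Hence, for our cut-offs,
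\[I(\bv,\varphi)\ge I(\Phi,\varphi)-C\int_{\supp\varphi}|\bv-\Phi|_{2,x}\,dx\,,\qquad\Big|I(\Phi,\varphi)-\int\varphi\,\cD_Z\Big|\le o(1)|\supp\varphi|\,.\]
Together with \eqref{far} and Proposition \ref{selection}(iii), this gives
\begin{gather*}
I(\bv,\varphi_3)\ge I(\Phi_\lambda(Y),\varphi_3)-\mathrm{err}\,,\qquad I(\bv,\varphi_2)\ge\int\varphi_2\cD_X-\mathrm{err}\,,\\
I(\Phi_\lambda(Y),\varphi_1+\varphi_2)\le\int(1-\varphi_3)\cD_Y+\mathrm{err}\,.
\end{gather*}
By locality at $\lambda=1$ and the weak form of \eqref{cal}, we also have
\[\int\varphi_3\cD_X\le\int\varphi_3\cD_Y+\mathrm{err}\,,\qquad\int\varphi_1\cD_X\le\int\varphi_1\cD_{Y'}+\mathrm{err}\le\int\cD_{Y'}+\mathrm{err}\,.\]
Since $\sum_iI(\cdot,\varphi_i)=G/\eta$, we can add these inequalities to \eqref{near} and obtain
\[\frac{G(\bv)-G(\Phi_\lambda(Y))}\eta\ge c_0\sigma+\int(\cD_X-\cD_Y-\cD_{Y'})-\mathrm{err}\,.\]
The integral is nonnegative by Lemma \ref{super}, and $c_0$ does not depend on $L$. Choosing first $L$ large and then $\theta$ small makes the right hand side positive.
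\end{proof}

\section{Crystallization and the proof of minimality}\label{sec-crystal}
Let $d$ be large. Until Proposition \ref{crystal}, $Z$ is a nonempty periodic set which is $(d-4\log d)$-separated, and sums over $z$ run over $Z/\Lambda$. Define the site energy
\[\cH(z,Z)=\mathbb E\,H\big(z\,|\,\{y\in Z:\theta_y<\theta_z\}\big)=\frac12\sum_{y\ne z}U(|z-y|)+\mathbb E\,\cR\big(z\,|\,\{y\in Z:\theta_y<\theta_z\}\big)\,,\]
and put $\cH_\triangle=\cH(0,\Lambda_d)$. By \eqref{insertion}, $E_\lambda(\Phi_\lambda(Z))=\sum_z(\cE_\lambda+\cH(z,Z))$.

Set $\rho_n=d\sqrt{n+1/2}$. The \textit{neighbors} of $z$ are the other points of $Z\cap B_{\rho_1}(z)$. Two neighboring points $z,y$ form an \textit{edge} $e$, with strain $s_e=|z-y|-d$. If $z$ has exactly six neighbors $y_j$, let $\fd(z)$ be the minimum of $1$ and of
\[\min_{\alpha,\ \text{labelings}}\ \max_j|y_j-z-de^{i(\alpha+j\pi/3)}|\,.\]
Otherwise let $\fd(z)=1$. Put $\mathsf s(z)=\sum_{e\ni z}s_e$ if $\fd(z)<1$, and $\mathsf s(z)=0$ otherwise. Finally split
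\[\cH(z,Z)=\frac12\sum_{e\ni z}U(d+s_e)+T(z)\,,\qquad\cH_\triangle=3U(d)+T_\triangle\,.\]

\subsection{The many-body terms}
\begin{lemma}\label{long}
We have $|T_\triangle|\le C\eta e^{-1.1d}$. There is a number $\gamma=\gamma(\lambda,d)$ with $|\gamma|\le C\eta e^{-1.1d}$ such that
\[\Big|\sum_z\big(T(z)-T_\triangle-\gamma\,\mathsf s(z)\big)\Big|\le C\eta e^{-1.1d}\sum_z\fd(z)^2\,.\]
\end{lemma}
\begin{proof}
\fbox{\textit{Step 1}.} Write $T=\sum_{n\ge1}t_n$. Here $t_1(z)$ is the $\cR$-term of $\cH(z,Z\cap B_{\rho_1}(z))$, and
\[t_n(z)=\cH(z,Z\cap B_{\rho_n}(z))-\cH(z,Z\cap B_{\rho_{n-1}}(z))\qquad\text{for }n\ge2\,.\]
Regard $t_n$ as a function of finitely many labeled points. It is invariant under rigid motions. We use \eqref{U} and $\rho_1>1.2d$ for the pair terms, and a weighted geometric mean of the two bounds in Proposition \ref{marginal} for the rest. This gives
\[\|t_n\|_*\le\tau_n:=C\eta e^{-1.1d}e^{-c\sqrt n}\,.\]
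Let $t_n^\triangle$ be the value of $t_n$ on $\Lambda_d$. It suffices to find $\gamma_n=O(n\tau_n)$ such that
\begin{equation}\label{each-n}
\Big|\sum_z\big(t_n(z)-t_n^\triangle-\gamma_n\mathsf s(z)\big)\Big|\le Cn^{10}\tau_n\sum_z\fd(z)^2\,.
\end{equation}

\fbox{\textit{Step 2}.} Let $M(z)$ be the maximum of $\fd$ on $Z\cap B_{10\rho_n}(z)$, so that $\sum M^2\le Cn\sum\fd^2$. Call $z$ \textit{flat} if $M(z)\le\epsilon_0n^{-2}$, where $\epsilon_0$ is a small constant. There are at most $Cn^5\sum\fd^2$ points per period that are not flat.

Near a flat point, the hexagons of two neighbors share an edge, so their angles $\alpha$ agree modulo $\pi/3$ up to $CM/d$. After $k$ steps along edges the error in position is therefore at most $Ck^2M$. So, after a rigid motion taking $z$ to $0$, every point of $\Lambda_d\cap B_{6\rho_n}$ lies within $CnM(z)$ of a point of $Z$. By separation this point is unique, and $Z$ has no other points in $B_{5\rho_n}$. We call this correspondence the \textit{chart} at $z$. The norms of lattice points have the form $d\sqrt k$ with $k$ an integer. Hence, for small $\epsilon_0$, the chart respects the discs $B_{\rho_n}$ and $B_{\rho_{n-1}}$.

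\fbox{\textit{Step 3}.} Let $\Omega_n$ be the smallest lattice hexagon centered at $0$ that contains $\Lambda_d\cap B_{\rho_n}$; it lies in $B_{2\rho_n}$. For a displacement $\zeta$ of its points, let $\dot s_e$ be the linearized strains. The infinitesimal rotations of adjacent triangles differ by at most $C\max|\dot s_e|/d$. So $\zeta$ is within $Cn\max|\dot s_e|$ of an infinitesimal rigid motion. The differential of $t_n$ at the lattice vanishes on such motions. By the Hahn--Banach theorem it equals $\sum_{e\subset\Omega_n}c_e\dot s_e$, with $\sum|c_e|\le Cn\tau_n$. By averaging, we may assume that $c_e$ is invariant under rotations by $\pi/3$. For flat $z$, Taylor's formula gives
\[t_n(z)=t_n^\triangle+\sum_{e\subset\Omega_n}c_es_{e(z)}+O\big(n^3\tau_nM(z)^2\big)\,,\]
where $e(z)$ is the edge of $Z$ corresponding to $e$ in the chart at $z$.

Set $\gamma_n=\frac16\sum c_e$, and sum over flat $z$. Consider an edge of $Z$ such that all points within distance $3\rho_n$ of it are flat. The charts at these points agree up to lattice translations and rotations by multiples of $\pi/3$. As the center varies, the edge therefore occupies each position in $\Omega_n$ with a given direction exactly once. Its total coefficient is $\frac13\sum c_e=2\gamma_n$, the same as in $\gamma_n\sum_z\mathsf s(z)$.

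Any other edge that occurs in either sum has $|s_e|\le1$ and coefficient $O(n^2\tau_n)$. There are at most $Cn$ such edges for each point that is not flat. Such a point also contributes $O(\tau_n)$ through $t_n-t_n^\triangle$. This proves \eqref{each-n}.
\end{proof}

\subsection{The nearest neighbor terms}
Define the pressure and the chemical potential by
\begin{equation}\label{pressure}
P=-\frac{2\sqrt3}d\Big(\frac12U'(d)+\gamma\Big)\,,\qquad\mu=\cE_\lambda+\cH_\triangle+Pa_d\,.
\end{equation}
By \eqref{U} and Lemma \ref{long}, as $d\to\infty$ and uniformly in $\eta$,
\begin{equation}\label{sizes}
P=(\sqrt3+o(1))\frac{U(d)}d\,,\qquad\mu-\cE_\lambda=\Big(\frac32+o(1)\Big)d\,U(d)\le C\eta e^{-d/2}\,.
\end{equation}
Let $V_z$ be the Voronoi cell of $z$ in $Z$.

\begin{lemma}\label{short}
For large $d$ and every $z\in Z$,
\[F(z):=\frac12\sum_{e\ni z}U(d+s_e)-3U(d)+\gamma\,\mathsf s(z)+P(|V_z|-a_d)\ge c\,\frac{U(d)}d\,\fd(z)^2\,.\]
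\end{lemma}
\begin{proof}
We use the following classical fact \cite{FT,Hales}. In a $1$-separated planar set every Voronoi cell has area at least $\sqrt3/2$, with equality only for the regular hexagon of inradius $\frac12$. In the equality case, all points other than the center and its six neighbors are at distance at least $\sqrt3$ from the center.

Fix a small $\epsilon_1>0$. Rescaling by $d$ and arguing by compactness, we find $c_1>0$ such that for large $d$ one of two cases occurs. In the first case $|V_z|\ge a_d+c_1d^2$, and then $F(z)\ge U(d)$ by \eqref{sizes}.

In the second case $z$ has exactly six neighbors, and they determine $V_z$. Their distances are $d+s_j$ and the angles between them are $\frac\pi3+\phi_j$, with $|s_j|\le\epsilon_1d$, $|\phi_j|\le\epsilon_1$ and $\sum\phi_j=0$. The ratio $|V_z|/d^2$ is a smooth function of $(s/d,\phi)$. For $s=0$ it equals $\frac14\sum\tan(\frac\pi6+\frac{\phi_j}2)$, which is strictly convex. Taylor's formula and Young's inequality give
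\[|V_z|-a_d\ge\frac d{2\sqrt3}\sum s_j+cd^2|\phi|^2-C|s|^2\,.\]
By \eqref{U} and \eqref{R},
\[U(d+s_j)-U(d)-U'(d)s_j\ge cU(d)\min(s_j^2,|s_j|)\,.\]
This absorbs the term $CP|s|^2$, because $s_j^2/d\le\max(\epsilon_1,1/d)\min(s_j^2,|s_j|)$. By \eqref{pressure} the linear terms add up to $\gamma(\mathsf s(z)-\sum s_j)$. Hence
\[F(z)\ge cU(d)\Big[\sum\min(s_j^2,|s_j|)+d|\phi|^2\Big]+\gamma\Big(\mathsf s(z)-\sum s_j\Big)\,.\]
The bracket is at least $c\,\fd(z)^2/d$. The last term vanishes unless $\fd(z)=1$, and in that case it is $O(d|\gamma|)=o(U(d)/d)$.
\end{proof}

\begin{proposition}\label{crystal}
Let $d$ be large and let $\mu$ be given by \eqref{pressure}. Every $R$-separated periodic set $Z$ satisfies $G(\Phi_\lambda(Z))\ge-P|\T|$. Equality holds if and only if $Z$ is the image of $\Lambda_d$ under a rigid motion.
\end{proposition}
\begin{proof}
Suppose that the smallest distance $r$ in $Z$ is less than $d-4\log d$. Remove the $\Lambda$-orbit of one point of a closest pair. In \eqref{insertion} the other point of the pair is present with probability at least $\frac12$. By \eqref{R} and \eqref{sizes}, the removal lowers $G$ by at least
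\[\tfrac12U(r)-\tfrac14U(r)-(\mu-\cE_\lambda)\ge\tfrac14d^2U(d)-2d\,U(d)>0\,.\]
After finitely many such steps the set is either empty, in which case $G=0>-P|\T|$, or nonempty and $(d-4\log d)$-separated. In the latter case $\sum_z|V_z|=|\T|$. Lemmas \ref{long} and \ref{short} give
\[G(\Phi_\lambda(Z))+P|\T|=\sum_zF(z)+\sum_z\big(T(z)-T_\triangle-\gamma\,\mathsf s(z)\big)\ge\Big(c\,\frac{U(d)}d-C\eta e^{-1.1d}\Big)\sum_z\fd(z)^2\,.\]
The coefficient is positive for large $d$, uniformly in $\eta$, by \eqref{U}. Equality thus forces that no point was removed and that $\fd\equiv0$. By Step 2 of Lemma \ref{long}, $Z$ is then a rigid copy of $\Lambda_d$. Conversely, such a set gives equality by the definition of $\mu$.
\end{proof}

\subsection{Proof of the main results}
\begin{proof}[Proof of Theorems \ref{main} and \ref{main-field}]
Take $\lambda_0-1\le\theta$ small. Take $d_0$ so large that Proposition \ref{crystal} holds and that \eqref{sizes} gives $\mu-\cE_\lambda\le\theta\eta$. Set $\ba=\Phi_\lambda(\Lambda_d)$ and $h=\mu/4\pi$, so that $\mathcal G_h=G+h^2|\T|$ on every torus.

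Fix a torus and a degree. By the direct method $E_\lambda$ has a minimizer $\bv$, and every minimizer is a smooth solution in a suitable gauge. If $u\equiv0$, then
\[\mathsf g=\big(B-\tfrac12\big)^2+\eta\Big(\tfrac14-\big(\tfrac\omega2+o(1)\big)B\Big)\ge\eta\Big(\frac{1-\omega}4-o(1)\Big)>0\,,\]
so $G(\bv)>-P|\T|$. Otherwise Propositions \ref{clusters} and \ref{crystal} give $G(\bv)\ge-P|\T|$. Equality holds exactly when $\bv$ is gauge equivalent to $\Phi_\lambda(Z)$ for a rigid copy $Z$ of $\Lambda_d$. This proves Theorem \ref{main-field}(i), and hence Theorem \ref{main}.

For Theorem \ref{main-field}(ii), the upper bound follows by restricting $\ba$ to the square. For the lower bound take a pair on $(0,L)^2$; by truncation we may assume $|u|\le1$. Multiply $u$ by a cut-off that vanishes within distance $1$ of the boundary and equals $1$ beyond distance $2$. In the layer where it vanishes, replace $B$ by a constant in $[0,2\pi]$ that makes the total flux a multiple of $2\pi$. This defines a pair on the square torus. For every $\epsilon>0$, its energy is at most $(1+\epsilon)\mathcal G_h(\bv)+C_\epsilon L$. We apply (i), let $L\to\infty$, and then let $\epsilon\to0$.
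\end{proof}

\appendix
\section{Uniform linear estimates}
\begin{lemma}\label{linear}
There are $C,\kappa>0$ such that, for large $R_0$ and every admissible $Z$, the operator $\mathcal M_Z:C^{2,1/2}\to C^{0,1/2}$ is invertible and
\[|\bw|_{2,x}\le C\sup_ye^{-\kappa|x-y|}|\mathcal M_Z\bw|_{0,y}\,.\]
Likewise $-\Delta+|u_\bb|^2:C^{k+2,1/2}\to C^{k,1/2}$ has a uniformly bounded inverse for $k=0,1$.
\end{lemma}
\begin{proof}
For the vacuum the operator is $-\Delta+1$. For a single vortex a direct computation gives
\[\mathcal L_*(\xi,a)=\Big(-D^2\xi+\big(1-\tfrac32m\big)\xi+2ia\cdot Du_*\,,\ -\Delta a+(1-m)a+2\langle iDu_*,\xi\rangle\Big)\,.\]
The operator $(-D^2+1,-\Delta+1)$ is invertible between the two H\"older spaces, by Kato's inequality and Schauder estimates. The operator $\mathcal L_*+\mathcal K$ is a compact perturbation of it, so it is Fredholm of index zero.

A bounded element $\bw$ of its kernel decays exponentially, again by Kato's inequality. Pair the equation with the element $\mathbf t\in\ker\mathcal L_*$ that defines $\mathcal K\bw$. This gives $\int\chi|\mathbf t|^2=0$, so $\xi(0)=0$. Then $\bw\in\ker\mathcal L_*$, and hence $\bw=\mathbf t=0$. Thus $\mathcal L_*+\mathcal K$ is invertible.

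Let $\mathcal M_z$ be the translate of $\mathcal L_*+\mathcal K$ to $z$, and let $\mathcal M_\infty=-\Delta+1$. On $\supp\phi_i$ the operator $\mathcal M_Z$ differs from $\mathcal M_i$ by $O(e^{-cR_0})$, and the commutators with $\phi_i$ are $O(1/R_0)$. So $\sum_i\phi_i\mathcal M_i^{-1}\phi_i$ is a left and a right inverse of $\mathcal M_Z$ up to $O(1/R_0)$, and a Neumann series gives the inverse. Conjugating by $\exp(-\kappa\sqrt{1+|\cdot-x|^2})$ changes $\mathcal M_Z$ by $O(\kappa)$. This gives the weighted estimate for small $\kappa$.

The scalar operator is treated in the same way, since $-\Delta+|u_*|^2$ has trivial kernel.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Abr} A. A. Abrikosov, \textit{On the magnetic properties of superconductors of the second group}, Soviet Phys. JETP 5 (1957).
\bibitem{AS} A. Aftalion and S. Serfaty, \textit{Lowest Landau level approach in superconductivity for the Abrikosov lattice close to $H_{c_2}$}, Selecta Math. 13 (2007).
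\bibitem{BL} X. Blanc and M. Lewin, \textit{The crystallization conjecture: a review}, EMS Surv. Math. Sci. 2 (2015).
\bibitem{Bog} E. B. Bogomol'nyi, \textit{The stability of classical solutions}, Soviet J. Nuclear Phys. 24 (1976).
\bibitem{CaL} L. Caffarelli and W. Littman, \textit{Representation formulas for solutions to $\Delta u-u=0$ in $\R^n$}, in: Studies in Partial Differential Equations, MAA, 1982.
\bibitem{CL} M. Cicalese and G. P. Leonardi, \textit{A selection principle for the sharp quantitative isoperimetric inequality}, Arch. Ration. Mech. Anal. 206 (2012).
\bibitem{FT} L. Fejes T\'oth, \textit{Lagerungen in der Ebene, auf der Kugel und im Raum}, Springer, 1953.
\bibitem{GS1} S. Gustafson and I. M. Sigal, \textit{The stability of magnetic vortices}, Comm. Math. Phys. 212 (2000).
\bibitem{GS2} S. Gustafson and I. M. Sigal, \textit{Effective dynamics of magnetic vortices}, Adv. Math. 199 (2006).
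\bibitem{Hal} A. Halavati, \textit{Quantitative stability of Yang--Mills--Higgs instantons in two dimensions}, arXiv preprint (2023).
\bibitem{Hales} T. Hales, \textit{Cannonballs and honeycombs}, Notices Amer. Math. Soc. 47 (2000).
\bibitem{JT} A. Jaffe and C. Taubes, \textit{Vortices and Monopoles}, Birkh\"auser, 1980.
\bibitem{KRA} W. H. Kleiner, L. M. Roth and S. H. Autler, \textit{Bulk solution of Ginzburg--Landau equations for type II superconductors: upper critical field region}, Phys. Rev. 133 (1964).
\bibitem{Luk} I. Luk'yanchuk, \textit{Theory of superconductors with $\kappa$ close to $1/\sqrt2$}, Phys. Rev. B 63 (2001).
\bibitem{Mod} L. Modica, \textit{A gradient bound and a Liouville theorem for nonlinear Poisson equations}, Comm. Pure Appl. Math. 38 (1985).
\bibitem{Odeh} F. Odeh, \textit{Existence and bifurcation theorems for the Ginzburg--Landau equations}, J. Math. Phys. 8 (1967).
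\bibitem{PS} M. Petrache and S. Serfaty, \textit{Crystallization for Coulomb and Riesz interactions as a consequence of the Cohn--Kumar conjecture}, Proc. Amer. Math. Soc. 148 (2020).
\bibitem{SS} E. Sandier and S. Serfaty, \textit{From the Ginzburg--Landau model to vortex lattice problems}, Comm. Math. Phys. 313 (2012).
\bibitem{Sha} L. S. Shapley, \textit{A value for $n$-person games}, in: Contributions to the Theory of Games II, Princeton University Press, 1953.
\bibitem{ST} I. M. Sigal and T. Tzaneteas, \textit{Abrikosov vortex lattices at weak magnetic fields}, J. Funct. Anal. 263 (2012).
\bibitem{Spe} J. M. Speight, \textit{Static intervortex forces}, Phys. Rev. D 55 (1997).
\bibitem{Stu} D. Stuart, \textit{Dynamics of abelian Higgs vortices in the near Bogomolny regime}, Comm. Math. Phys. 159 (1994).
\bibitem{The} F. Theil, \textit{A proof of crystallization in two dimensions}, Comm. Math. Phys. 262 (2006).
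\bibitem{TS} T. Tzaneteas and I. M. Sigal, \textit{On Abrikosov lattice solutions of the Ginzburg--Landau equation}, Math. Model. Nat. Phenom. 8 (2013).
\bibitem{Zhao} J. Zhao, \textit{Convergence of the self-dual abelian Higgs gradient flow}, arXiv:2603.24900 (2026).
\end{thebibliography}
\end{document}
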